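# Equivariant codimension-two width, and positive scalar curvature for torsion-free fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal cover of a closed $n$-manifold of positive scalar curvature maps equivariantly to an $(n-2)$-dimensional complex on which the fundamental group acts properly. This gives Gromov's strong conjecture in every dimension. Combined with the Stolz–Jung theorem, our result determines which closed oriented manifolds of dimension at least five with torsion-free fundamental group admit positive scalar curvature, when the manifold is spin or its universal cover is not spin.

## 1. Introduction

Liokumovich–Maximo [LM] and Liokumovich–Wang [LW] sliced complete 3-manifolds with scalar curvature $R\ge6$ by surfaces of bounded diameter and area. This is the three-dimensional case of Gromov's principle that positive scalar curvature makes an $n$-manifold look $(n-2)$-dimensional [G1, G2].

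For a closed manifold $M$ with torsion-free fundamental group $\Gamma$, the topological form of this principle is *Gromov's strong conjecture*: the classifying map $c:M\to B\Gamma$ deforms into the $(n-2)$-skeleton.

**Previous results.**

- Bolotov–Dranishnikov [BD] treated spin manifolds, assuming the strong Novikov conjecture and the injectivity of $ko_n(B\Gamma)\to KO_n(B\Gamma)$.
- Chodosh–Li [CL] excluded aspherical manifolds of dimensions 4 and 5. Gromov independently did so in dimension 5.
- In 2026, OpenAI [O1] proved that $c_*[M]=0$ *rationally*, in all dimensions. This was extended to higher $\widehat A$-genera in [HA].
- The companion preprints [O2] announce the uniform bound for the Urysohn $(n-2)$-width.

I cite [O1, O2] from memory and from the account of [O1] in [HA]. No result from them is used below.

These results do not give the strong conjecture. Rational statements miss torsion classes. A width bound on $\widetilde M$ is not equivariant, and a width bound on $M$ may collapse short noncontractible loops.

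**New results.** Write $\lambda(g)$ for the lowest eigenvalue of $-4\Delta_g+R_g$. It is positive if $R_g>0$. Simplicial complexes carry their standard piecewise Euclidean metrics.

**Theorem 1.** *Let $(M^n,g_0)$ be closed and connected, with $n\ge2$ and $\lambda(g_0)>0$. Let $\Gamma=\pi_1M$ and $\varepsilon>0$. There is a simplicial complex $P$ of dimension at most $n-2$, with a proper cocompact $\Gamma$-action, that has the following property. For every $\ell>0$ there are a metric $g$ on $M$ with $\lambda(g)\ge\lambda(g_0)-\varepsilon$ and an equivariant $\ell$-Lipschitz map $(\widetilde M,g)\to P$.*

**Corollary 2 (Gromov's strong conjecture).** *If $M^n$ is closed and connected, has positive scalar curvature, and $\Gamma$ is torsion-free, then $c$ is homotopic to a map into the $(n-2)$-skeleton of $B\Gamma$.*

**Theorem 3.** *Let $M^n$ be closed, connected and oriented, with $n\ge5$ and torsion-free fundamental group $\Gamma$.*

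1. *If $M$ is spin, it admits positive scalar curvature if and only if $c_*[M]_{ko}=0$ in $ko_n(B\Gamma)$.*
2. *If $\widetilde M$ is not spin, $M$ admits positive scalar curvature if and only if $c_*[M]=0$ in $H_n(B\Gamma;\mathbb Z)$.*

For trivial $\Gamma$ this is the classification of Gromov–Lawson [GL] and Stolz [St]. Sufficiency is the Stolz–Jung theorem [RS, F]. Necessity is new and uses no form of the Novikov conjecture. The analogous criterion in periodic $KO$-homology is false, even for torsion-free groups [DSS]. We do not obtain area bounds for the fibres.

**Method.** The proof has three steps.

Section 3 contains the main new idea. A Bochner formula gives, at each metric, a bounded infinitesimal stretch that treats all sheets of $\widetilde M$ at once. We integrate these stretches by using them as a feedback control in a very short Ricci flow. This uses Perelman's monotonicity [P] and estimates in the spirit of Simon [Si].

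Section 4 turns the result into Lipschitz bounds, using graph deformations of the type introduced in [SY]. The idea of applying such deformations successively to many functions comes from [O1, O2]. So, as I recall it, does the idea of beating the exponential growth of $\Gamma$ with a rapidly growing penalty.

Section 5 lowers the dimension of the target by descent along Gromov's $\mu$-bubbles [G2]. Singular sets are handled with superharmonic functions, as in [BW, BZ].

## 2. Conventions

For a smooth positive measure $\mu=e^{-f}dv_g$, put
$$S(g,\mu)=R+2\Delta f-|df|^2,\qquad \mathrm{Ric}_f=\mathrm{Ric}+\nabla^2f,\qquad \operatorname{div}_\mu X=\operatorname{div}X-Xf .$$
For compactly supported $\psi$,
$$Q_g(\psi):=\int(4|d\psi|^2+R\psi^2)\,dv_g=\int\big(|2d\psi+\psi\,df|^2+S\psi^2\big)\,dv_g. \tag{2.1}$$
Write $g\succeq V$ if $Q_g(\psi)\ge\int V\psi^2dv_g$ for all such $\psi$. For smooth $V$, this is equivalent to the existence of $\mu$ with $S(g,\mu)\ge V$. One takes $e^{-f/2}$ to be a first eigenfunction or, on an open manifold, a positive solution obtained by exhaustion.

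After one integration by parts, the coefficients of $Q_g$ involve only $g$ and its first derivatives. Thus, on compact domains, $Q_g$ depends smoothly on $g$ in the $C^1$ topology.

Theorem 1 is trivial for finite $\Gamma$, so assume $\Gamma$ is infinite. We may also assume $\varepsilon$ is small. Let $\varpi:\widetilde M\to M$ be the covering, and let $B(r)$ be the $g_0$-ball about a fixed point $o\in\widetilde M$. Objects on $M$ are lifted without comment, and $\varpi_*$ denotes summation over fibres.

Fix finitely many smooth nonnegative functions on $M$, supported in small balls, whose squares sum to $1$. For large $D$, let $\chi_1,\dots,\chi_N$ be those of their lifts to single sheets whose supports meet $\overline{B(3D)}$. Each fibre has at most $N$ points in the union of these supports. Moreover $N\le e^{CD}$, with $C$ independent of $D$. Let $p$ be an even integer in $[D^{3/2},D^{3/2}+2]$.

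## 3. A controlled Ricci flow

**Proposition 3.1.** *For all large $D$ there are a metric $g\ge g_0/2$ and a measure $\mu$ on $M$, and a smooth function $u:\widetilde M\to[0,1]$, equal to $1$ on $B(D)$ and to $0$ outside $B(3D)$, such that*
$$S(g,\mu)\ge\lambda(g_0)-4\varepsilon+(6/5)^p|du|_g\quad\text{on }\widetilde M .$$

### 3.1 The functional

Take $D\ge6$ so large that
$$4000\,np/D^2+pN2^{-p}\le\varepsilon/4. \tag{3.1}$$
Choose $\sigma_1>0$ with $K_1:=De^{2\sigma_1}\ge6(6/5)^p/\varepsilon$. For $\sigma\in[0,\sigma_1]$ put
$$K=De^{2\sigma},\qquad U(r)=\big(4r\exp(e^{-\sigma})\big)^p .$$
Then $\partial_\sigma U=-pe^{-\sigma}U$. The inequality $x^{p-2}\le4(x^p+2^{-p})$ gives
$$U''\le500p^2(U+2^{-p}). \tag{3.2}$$
Fix a smooth convex function $\Phi$ on $[0,\infty)$ with $\Phi=0$ on $[0,1]$ and $\Phi'=1$ on $[2,\infty)$.

Choose $v,b\in C_c^\infty(\widetilde M;[0,1])$ with $v=1$ on $B(D)$, $v=0$ outside $B(3D)$, and $b=1$ on $\operatorname{supp}v$. We can arrange
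$$|dv|_g\le1/D,\qquad K_1|db|_g\le1/2\qquad\text{for all }g\ge g_0/2.$$
Choose smooth bounded domains with $\operatorname{supp}b\subset\Omega'\Subset\Omega$. Let $N_1$ bound the number of points of a fibre in $\Omega$.

A *state* is a triple $z=(g,u,\sigma)$ in which:

- $g>g_0/2$ is a $C^1$ metric on $M$, and $\sigma\in[0,\sigma_1]$;
- $u\in C^1(\overline\Omega)$ and $|u|<2$;
- $u=0$ and $K_1|du|_g<1$ on $\partial\Omega$.

Extend $u$ by zero and define the continuous function
$$V_z=\varpi_*\big[\Phi(K|du|_g)+U(u-v)\big].$$
Let $\Lambda(z)$ be the lowest eigenvalue of $-4\Delta+R-V_z$. Then $\Lambda(g_0,v,0)=\lambda(g_0)$.

Fix $q=n+3$. At a state of class $W^{2,q}$ this eigenvalue is simple, with a positive normalized eigenfunction $e^{-f/2}\in W^{2,q}$. Near such a state, $\Lambda$ is therefore continuously differentiable in the $C^1$ topology.

Put $\mu=e^{-f}dv_g$ and
$$\xi=K\nabla u,\qquad Y=\Phi'(|\xi|)\frac{\xi}{|\xi|},\qquad \Pi(Y)=\frac{Y\otimes Y}{|Y|},\qquad T=\tfrac12\varpi_*\big(|\xi|\Pi(Y)\big),$$
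with $\Pi(0)=0$. Perelman's first variation formula, at fixed $\mu$, gives
$$\begin{aligned}
d\Lambda(k,\phi,1)={}&\int_M\langle T-\mathrm{Ric}_f,k\rangle\,d\mu+\int_\Omega\big(K\operatorname{div}_\mu Y-U'(u-v)\big)\phi\,d\mu\\
&+\int_\Omega\big(pe^{-\sigma}U(u-v)-2|\xi||Y|\big)\,d\mu .
\end{aligned}\tag{3.3}$$

### 3.2 A good direction

**Lemma 3.2.** *There is a constant $A$ with the following property. For every smooth state and every smooth positive probability measure $\mu$ on $M$, there are a smooth symmetric tensor $k$ with $0\le k\le Ag$ and a function $w\in C_c^\infty(\Omega';[0,1])$ such that the right side of (3.3), with $\phi=A(w-u)$, is at least $-\frac\varepsilon2e^{-\sigma}$.*

*Proof.* Embed $\overline\Omega$ in a closed $n$-manifold $X$. Extend $g$ and $\mu$ smoothly, and extend $u,v,b,Y$ by zero. For $\delta>0$, let $\hat u$ minimize
$$\int_X\Big(\Phi(K|d\hat u|)+\tfrac\delta2|d\hat u|^2+U(\hat u-v)\Big)d\mu .$$
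By truncation, $0\le\hat u\le1$. By uniform ellipticity, $\hat u$ is smooth. Define $\hat\xi,\hat Y$ from $\hat u$ as above. Then
$$\operatorname{div}_\mu J=U'(\hat u-v),\qquad J=K\hat Y+\delta\nabla\hat u. \tag{3.4}$$
Below, $o(1)$ refers to $\delta\to0$ with the state and $\mu$ fixed. Comparison with the zero function bounds $\int|d\hat u|\,d\mu$.

*Localization.* Test (3.4) with $(\hat u-b)_+$. We have $b\ge v$ and $K|db|\le\frac12$, and $|\hat\xi|\ge1$ wherever $\hat Y\ne0$. Hence
$$\int_{\{\hat u>b\}}\Big(\tfrac12|\hat Y|+U'(\hat u-v)(\hat u-b)\Big)d\mu=O(\delta).$$
Also $\hat Y=0$ where $\hat u=0$. So $\hat u$ and $\hat Y$ tend to zero in $L^1(\{b=0\})$.

Fix $\chi\in C_c^\infty(\Omega';[0,1])$ equal to $1$ on $\operatorname{supp}b$, and set
$$w=\chi\hat u,\qquad k=a\,\varpi_*\big(\chi\Pi(\hat Y)\big),\qquad a=\frac{D^2e^\sigma}{500p}.$$
Then $0\le k\le aN_1g$, and $a\ge8$ by (3.1). Dropping $\chi$ on $\Omega$ changes (3.3) by $o(1)$. We estimate the terms of (3.3) in turn.

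*The $\phi$ term.* By convexity, the quantities
$$m_1=\langle Y-\hat Y,\xi-\hat\xi\rangle,\qquad m_2=\big(U'(u-v)-U'(\hat u-v)\big)(u-\hat u)$$
are nonnegative. Testing (3.4) with $u-\hat u$ shows that the $\phi$ term is at least
$$A\int_\Omega(m_1+m_2)\,d\mu-o(1). \tag{3.5}$$

*The Ricci term.* Put $Z=\Phi'(2|\hat\xi|)\hat\xi/|\hat\xi|$, so that $|Z|\le1$ and $\hat Y\otimes Z=\Pi(\hat Y)$. The integrated Bochner identity is
$$\int_X\mathrm{Ric}_f(J,Z)\,d\mu=\int_X\big(\operatorname{div}_\mu J\,\operatorname{div}_\mu Z-\operatorname{tr}(\nabla J\,\nabla Z)\big)d\mu .$$
Here $\nabla J=A_1\nabla^2\hat u$ and $\nabla Z=A_2\nabla^2\hat u$, with $A_1,A_2$ symmetric and nonnegative. The trace is therefore nonnegative. The first term on the right equals $-\int U''(\hat u-v)\,Z(\hat u-v)\,d\mu$, and $Z\hat u\ge0$. Thus
$$\int_M\langle\mathrm{Ric}_f,k\rangle\,d\mu\le\frac a{KD}\int_{\operatorname{supp}v}U''(\hat u-v)\,d\mu+o(1).$$

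Let $\theta>0$. Below, $C_\theta$ is independent of the state, of $\mu$ and of $\delta$. The values of $u$ and $\hat u$ are bounded, and $m_2>0$ unless $u=\hat u$. By compactness, $U''(\hat u-v)-U''(u-v)$ is bounded by any prescribed positive number plus a constant multiple of $m_2$. Using (3.2), we obtain
$$\int_M\langle\mathrm{Ric}_f,k\rangle\,d\mu\le pe^{-\sigma}\Big(\int_\Omega U(u-v)\,d\mu+N2^{-p}\Big)+\theta+C_\theta\!\int_\Omega m_2\,d\mu+o(1). \tag{3.6}$$

*The $T$ term.* Put $e=(|\xi|-2)_+$ and $y=\varpi_*|Y|$. We first claim
$$(1+e)|Y-\hat Y|^2\le Cm_1. \tag{3.7}$$
For $e=0$, this is the cocoercivity of the Lipschitz gradient of a convex function. For $e>0$, apply that case to $\xi-eY$, which has the same $Y$. Then add $e\langle Y-\hat Y,Y\rangle\ge\frac e2|Y-\hat Y|^2$, which holds because $|\hat Y|\le1=|Y|$.

Now $2T\ge\varpi_*((1+e)\Pi(Y))$ and $|\varpi_*\Pi(Y)|^2\ge y^2/n$, and $\Pi$ is $3$-Lipschitz. Therefore
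$$2\langle T,\varpi_*\Pi(\hat Y)\rangle\ge\frac{y^2}n+\varpi_*e-3\varpi_*\big((N_1+e)|Y-\hat Y|\big).$$
By (3.7) and Young's inequality,
$$a\langle T,\varpi_*\Pi(\hat Y)\rangle\ge\frac a{2n}y^2+\frac a4\varpi_*e-\theta-C_\theta\varpi_*m_1. \tag{3.8}$$

*Conclusion.* We have $2\varpi_*(|\xi||Y|)\le4y+2\varpi_*e$ and $\frac a{2n}y^2-4y\ge-8n/a$. Take $A$ larger than $C_\theta$ and $\max_\sigma aN_1$. By (3.5), (3.6) and (3.8), the right side of (3.3) is at least
$$-\frac{8n}a-pN2^{-p}e^{-\sigma}-2\theta-o(1).$$
Choose $\theta=\varepsilon e^{-\sigma_1}/10$, use (3.1), and take $\delta$ small. ∎

### 3.3 Integrating the directions

Lemma 3.2 gives no bound on the derivatives of $k$ or $w$. Ricci flow supplies the missing compactness.

**Lemma 3.3.** *There is $C_1$ such that the following holds for all sufficiently small $\eta>0$. Let $\bar z=(\bar g,\bar u,\bar\sigma)$ be any smooth state with $\bar g\ge\frac34g_0$ and $\bar u\in C_c^\infty(\Omega';[0,1])$. Then there is a smooth state $z=(g,u,\sigma)$, with $u\in C_c^\infty(\Omega';[0,1])$, such that*
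$$g\ge(1-C_1\eta^2)\bar g,\qquad \sigma\ge\min(\sigma_1,\bar\sigma+\eta/2),$$
$$\Lambda(z)\ge\Lambda(\bar z)-\varepsilon(e^{-\bar\sigma}-e^{-\sigma})-2\eta^2 .$$

*Proof.* Constants $C$ depend only on $n$ and $A$. Constants $\bar C$ may also depend on $\bar z$ and the fixed data. Choose a time $\tau\le1$ with $\bar C\tau\le\eta^2$ for each of the finitely many constants $\bar C$ below.

Let $\mathcal W$ be the DeTurck vector field of $g$ relative to $\bar g$, and put $\Box=\partial_t-g^{ij}\bar\nabla_i\bar\nabla_j$. On functions, $\Box=\partial_t-\Delta_g-\mathcal W$. Starting from $\bar z$, consider on $[0,\tau]$ the system
$$\partial_tg=-2\mathrm{Ric}+\mathcal L_{\mathcal W}g+\iota k,\qquad \Box u=\iota A(w-u),\qquad u|_{\partial\Omega}=0,\qquad\dot\sigma=\iota. \tag{3.9}$$
The control $(\iota,k,w)$ is piecewise constant in time and smooth in space, with
$$\iota\in\{0,\eta/\tau\},\qquad 0\le k\le2A\bar g,\qquad w\in C_c^\infty(\Omega';[0,1]).$$
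We stop if $\sigma$ reaches $\sigma_1$.

*Step 1: estimates for every control.* Put $h=g-\bar g$, and take norms in $\bar g$. While $|h|$ is small, the Ricci–DeTurck equation [Si] gives
$$|\Box h-\iota k|\le C_n|\bar\nabla h|^2+\bar C,\qquad \Box|h|^2\le-|\bar\nabla h|^2+C|h|\eta/\tau .$$
The maximum principle gives $|h|\le C\eta$. Since $k\ge0$, we also have
$$\Box\big(h-C_n|h|^2\bar g\big)\ge-C\eta^2\tau^{-1}\bar g .$$
Hence $h\ge-C_1\eta^2\bar g$, with $C_1=C_1(n,A)$.

On $M\times[0,t]$, the parabolic $L^q$ estimate and the interpolation inequality read
$$\|\bar\nabla^2h\|_q\le C\|(\partial_t-\bar\Delta)h\|_q+\bar C\|h\|_q,\qquad \|\bar\nabla h\|_{2q}^2\le C\|h\|_\infty\|\bar\nabla^2h\|_q .$$
The leading constants depend only on $n$. For the first estimate, localize in almost Euclidean charts of bounded overlap. For the second, integrate by parts.

For small $\eta$, independent of $\bar z$, we can therefore absorb both $(g^{ij}-\bar g^{ij})\bar\nabla_i\bar\nabla_jh$ and the quadratic gradient term. So $h$ is bounded in the parabolic Sobolev space $W^{2,1}_q$, independently of the control. Since $q>n+2$, it is bounded in $C^{1+\alpha,(1+\alpha)/2}$ for some $\alpha>0$. Schauder theory continues the solution up to time $\tau$, and it is smooth between switching times.

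Linear theory gives bounds of the same kind for $u$, and the maximum principle gives $0\le u\le1$. For the boundary gradient, choose a smooth function $\beta$ on $\overline\Omega$, positive in $\Omega$, with $\beta\ge1$ on $\Omega'$ and $\beta=c'(1-e^{-d/c''})$ near $\partial\Omega$. Here $d$ is the $\bar g$-distance to the boundary. For small $c''$ we have $g^{ij}\bar\nabla_i\bar\nabla_j\beta\le\bar C\beta$, so $u\le e^{\bar Ct}\beta\le2\beta$. For small $c'$, this gives $K_1|du|_g\le\frac12$ on $\partial\Omega$.

*Step 2: the uncontrolled part loses almost nothing.* Suppose $\iota=0$, and let $\mu$ be the ground state measure, so that $S(g,\mu)=V_z+\Lambda$. The identity $\operatorname{div}_\mu\mathrm{Ric}_f=\frac12dS$ gives Perelman's formula with a potential:
$$\dot\Lambda=2\int|\mathrm{Ric}_f|^2d\mu-\int\Box V_z\,d\mu .$$
Along this flow $\Box|du|^2=-2|\nabla^2u|^2$. By Kato's inequality and convexity, $\Box\Phi(K|du|)\le0$. Also
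$$\Box U(u-v)\le U'(u-v)\,g^{ij}\bar\nabla_i\bar\nabla_jv\le\bar C .$$
Since $d\Lambda$ is linear, for a general control we get
$$\dot\Lambda\ge-\bar C+\iota\,d\Lambda\big(k,A(w-u),1\big). \tag{3.10}$$

*Step 3: feedback.* Let $\mathcal K$ be the set of states that satisfy the closed pointwise bounds of Step 1 and $\|g\|_{W^{2,q}}+\|u\|_{W^{2,q}}\le B$. It is compact in $C^1$. By Chebyshev's inequality, we can fix $B$ so that every solution spends time at most $\tau/2$ outside $\mathcal K$.

For each $z\in\mathcal K$ there is an admissible pair $(k,w)$ with
$$d\Lambda_z\big(k,A(w-u),1\big)>-\varepsilon e^{-\sigma}. \tag{3.11}$$
Indeed, approximate $g,u$ and the ground state weight $f$ in $W^{2,q}$ by smooth data, and apply Lemma 3.2. The coefficients in (3.3) converge in $L^1$, while $k$ and $\phi$ stay uniformly bounded.

For fixed $(k,w)$, inequality (3.11) is open in the $C^1$ topology. By compactness there is $r>0$ such that each $z\in\mathcal K$ has a pair that works on the whole $C^1$-ball of radius $r$ about $z$. By Step 1 there is $\tau'>0$ such that every solution moves less than $r$ in time $\tau'$.

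Now run (3.9) with $\iota=0$ until the state lies in $\mathcal K$. Switch on the corresponding control for time $\tau'$, and repeat until time $\tau$. There are finitely many switches. Unless $\sigma$ reaches $\sigma_1$, the control is on for a total time of at least $\tau/2$. Integrating (3.10) and (3.11) gives the three required inequalities, with $\eta^2$ in place of $2\eta^2$.

Finally, replace $u$ by $\min(u,b)$. This does not increase $V_z$, because $b\ge v$ and $K|db|\le1$. Then mollify. The potentials converge boundedly almost everywhere, so we lose at most another $\eta^2$. ∎

*Proof of Proposition 3.1.* Start from $(g_0,v,0)$ and apply Lemma 3.3 at most $2\sigma_1/\eta+1$ times. The accumulated errors are $O(\eta)$. For small $\eta$ we keep $g\ge\frac34g_0$ and reach $\sigma_1$ with $\Lambda\ge\lambda(g_0)-2\varepsilon$. Since $\Phi(t)\ge\varepsilon(t-2)$, the ground state measure satisfies
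$$S(g,\mu)\ge\lambda(g_0)-4\varepsilon+\varepsilon K_1|du|+(4(u-v))^p .$$
Choose smooth functions $\beta_1,\beta_2$ such that:

- $\beta_1(r)=r$ for $|r|\le0.3$, with $|\beta_1|\le0.4$ and $0\le\beta_1'\le1$;
- $\beta_2=0$ below $0.4$ and $\beta_2=1$ above $0.6$, with $0\le\beta_2'\le6$.

The function $\beta_2(v+\beta_1(u-v))$ equals $v$ wherever $v\in\{0,1\}$. Its gradient is at most $6|du|+\mathbf 1_{\{|u-v|\ge0.3\}}$. It is the required function. ∎

## 4. A slowly varying equivariant map

### 4.1 Graph deformations

For a vector field $X$, put $\mathcal B(X)=(\operatorname{div}_\mu X)^2+2X(\operatorname{div}_\mu X)$.

Suppose $dw\ne0$ and let $\nu=\nabla w/|dw|$. Let $\mathrm{II}$ be the second fundamental form of the level sets of $w$. Let $S_{\rm lev}$ be their weighted scalar curvature for the induced metric and the measure $e^{-f}|dw|^{-1}dA$. The Gauss equation and the variation formula for mean curvature give
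$$S(g,\mu)=S_{\rm lev}-\big|\nabla^\top\log|dw|\big|^2-|\mathrm{II}|^2-\mathcal B(\nu). \tag{4.1}$$

A *profile* is an odd increasing diffeomorphism $y:\mathbb R\to\mathbb R$ such that $t/\sqrt{1+y(t)^2}$ is nondecreasing. Given a profile and a smooth function $w$, put
$$y=y(|dw|),\qquad W=\sqrt{1+y^2},\qquad X_w=\frac yW\nu,\qquad g'=g+y^2\,\nu^\flat\otimes\nu^\flat .$$
The last three are smooth, including at critical points of $w$.

**Lemma 4.1.** $S(g',\mu)\ge S(g,\mu)+\mathcal B(X_w)+|d\log W|^2_{g'}$.

*Proof.* Apply (4.1) to both metrics. The term $S_{\rm lev}$ is unchanged, while $\nu$, $\mathrm{II}$ and $|dw|$ are divided by $W$. Both $W$ and $|dw|/W$ are nondecreasing functions of $|dw|$. So the tangential gradient terms contribute at least $|\nabla^\top\log W|^2$.

For any function $\phi$,
$$\mathcal B(\phi\nu)=\phi^2\mathcal B(\nu)+2(\operatorname{div}_\mu\nu)\,\nu(\phi^2)+\nu\nu(\phi^2)-(\nu\phi)^2 .$$
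Adding this identity for $\phi=1/W$ and $\phi=y/W$ gives
$$\mathcal B(\nu)-\mathcal B(\nu/W)\ge\mathcal B(X_w)+(W^{-1}\nu\log W)^2 .$$
This proves the lemma on the closure of $\{dw\neq0\}$. Elsewhere it is trivial. ∎

**Lemma 4.2.** *On a closed manifold, consider $\operatorname{div}_\mu X_w=H(x,w)$, where $H$ is smooth and $\partial_wH>0$. Between a smooth subsolution $w_-$ and a smooth supersolution $w_+\ge w_-$ there is a unique smooth solution. It depends smoothly on parameters.*

*Proof.* Add $s\big(\operatorname{div}_\mu X_{w_-}-H(x,w_-)\big)$ to the right side, and use the continuity method from $s=1$ to $s=0$. The linearization is invertible, and comparison keeps the solution between $w_-$ and $w_+$.

Let $\mathcal A>0$ be the derivative of $X_w$ with respect to $\nabla w$. Then
$$\langle\nabla w,\nabla\operatorname{div}_\mu X_w\rangle=\tfrac12\operatorname{div}_\mu(\mathcal A\nabla|dw|^2)-\operatorname{tr}\big(\mathcal A(\nabla^2w)^2\big)-\mathrm{Ric}_f(X_w,\nabla w).$$
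Since $|X_w|\le1$, at a maximum of $|dw|$ this gives $(\partial_wH)|dw|^2\le C|dw|$. The gradient is bounded, so the equation is uniformly elliptic and the usual higher estimates apply. ∎

**Lemma 4.3.** *Let $w$ be a smooth function on $(M,g,\mu)$, and let $a,\kappa,\theta>0$. There are a metric $g'\ge g$ and a smooth function $\hat w$ with $|d\hat w|_{g'}\le2\kappa$ and*
$$S(g',\mu)\ge S(g,\mu)+\tfrac12a^2(\hat w-w)^2-2a(|dw|_g-\kappa)_+-\theta .$$
*In addition, either one of the following can be arranged.*

1. *$\min w\le\hat w\le\max w$.*
2. *$|\hat w-w|\le4\delta$, provided some smooth $w_0$ satisfies $|w-w_0|\le\delta$ and $|dw_0|_g\le a\delta^2/8$.*

*Proof.* Put $\tau=\theta/(2a\kappa)$, and use the profile with inverse
$$t=2\kappa y\sqrt{\frac{1+y^2}{\tau^2+y^2}} .$$
Then $|d\hat w|_{g'}\le2\kappa$ for every $\hat w$, and $|X_{\hat w}|\le\tau$ where $|d\hat w|_g\le\kappa$. Hence
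$$X_{\hat w}(\hat w-w)\ge-(|dw|-\kappa)_+-\tau\kappa .$$
For (1), solve $\operatorname{div}_\mu X_{\hat w}=a(\hat w-w)$ with constant barriers, and apply Lemma 4.1.

For (2), choose a smooth odd function $\vartheta$ on $(-3,3)$ that vanishes on $[-2,2]$, blows up at the ends, and satisfies $0\le\vartheta'\le2(1+|\vartheta|)^2$. Solve
$$\operatorname{div}_\mu X_{\hat w}=H:=a(\hat w-w)+a\delta\,\vartheta\big((\hat w-w_0)/\delta\big),$$
using barriers $w_0\pm r$ with $r$ close to $3\delta$. Where $|\hat w-w_0|\ge2\delta$, the two summands have the same sign, and $|H|\ge a\delta(1+|\vartheta|)$. The new term in $\mathcal B(X_{\hat w})$ is therefore at least $-2a\vartheta'|dw_0|\ge-H^2/2$. Lemma 4.1 applies again. ∎

### 4.2 The map

Let $P_0$ be the following complex. Its vertices are the nonempty sets $E\subset\Gamma$ with $\operatorname{diam}_{g_0}(Eo)\le8D$, and its simplices are the chains under inclusion. The group $\Gamma$ acts properly and cocompactly on $P_0$.

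**Proposition 4.4.** *Fix $D$ sufficiently large. For every $\ell>0$ there are a metric $g$ with $\lambda(g)\ge\lambda(g_0)-6\varepsilon$ and an $\ell$-Lipschitz map $t=(t_1,\dots,t_N):(M,g)\to\Delta^{N-1}$ with the following property.*

*On a neighbourhood of $\varpi^{-1}(\operatorname{supp}t_k)$ there is a locally constant equivariant map $E_k$ to the $k$-element vertices of $P_0$. For $j<k$, we have $E_j\subset E_k$ wherever both are defined.*

*Proof.* Take $g,\mu,u$ from Proposition 3.1. Let $e(x)$ be the maximum of $|du|_g$ over the fibre of $x$. Choose $C_0\ge1$, independent of $D$, bounding every $|d\chi_j|_g$. Put
$$\delta=\frac1{100N},\qquad a_1=\frac{20C_0N^2}{\delta^2},\qquad a_2=\frac{8C_0N}{\delta^2}.$$
Since $N\le e^{CD}$ and $p\ge D^{3/2}$, for large $D$ we have
$$(6/5)^p\ge2N(a_1+a_2). \tag{4.2}$$

*A Lipschitz reference function.* The functions $w_j=\varpi_*(\chi_ju)$ on $M$ satisfy $|dw_j|\le C_0+e$ and $u=\sum\chi_jw_j$. If $\operatorname{supp}\chi_j\subset B(D)$, put $\hat w_j=w_j$. To the other $w_j$, apply Lemma 4.3(1) successively, with $a=a_1$, $\kappa=C_0$ and $\theta=\varepsilon/N$.

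We obtain a metric $g_1\ge g$ and a function $u_1=\sum\chi_j\hat w_j\ge0$ with $|du_1|_{g_1}\le3C_0N$. Every fibre contains a point where $u_1=u=1$. Since $(u_1-u)^2\le\sum(\hat w_j-w_j)^2$, (4.2) gives
$$S(g_1,\mu)\ge\lambda(g_0)-5\varepsilon+2Na_2e+\tfrac12a_1^2(u_1-u)^2\quad\text{on }\widetilde M .$$

Let $\beta$ be smooth and odd, with $\beta(r)=r$ for $|r|\le\delta/2$, $|\beta|\le\delta$ and $0\le\beta'\le1$. Put $u_2=u_1+\beta(u-u_1)$. Then $u_2$ lies between $u$ and $u_1$, and
$$|u_2-u_1|\le\delta,\qquad |du_2|_{g_1}\le e+3C_0N\,\mathbf 1_{\{|u-u_1|\ge\delta/2\}} .$$
Let $e_2$ be the fibrewise maximum of $|du_2|_{g_1}$. By the choice of $a_1$,
$$S(g_1,\mu)\ge\lambda(g_0)-5\varepsilon+2Na_2e_2. \tag{4.3}$$

*Ordering the values.* Let $u_i^{(k)}(x)$ be the $k$-th largest value of $u_i$ on the fibre of $x$, counted with multiplicity. These are Lipschitz functions on $M$. They satisfy $|u_2^{(k)}-u_1^{(k)}|\le\delta$, $u_2^{(1)}\ge1$ and $u_2^{(N+1)}=0$.

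Let $\kappa>0$. Approximate $u_2^{(k)}$ and $u_1^{(k)}$ within $\delta/2$ by smooth functions with gradients at most $e_2+\kappa$ and $4C_0N$, respectively. Apply Lemma 4.3(2) successively to these $N$ pairs, with $a=a_2$, $\theta=\varepsilon/N$, and $2\delta$ in place of $\delta$.

By (4.3), the final metric has $\lambda\ge\lambda(g_0)-6\varepsilon$. It carries $2\kappa$-Lipschitz functions $v_k$ with $|v_k-u_2^{(k)}|\le9\delta$. Put $v_{N+1}=0$ and
$$s_k=(v_k-v_{k+1}-20\delta)_+,\qquad t_k=s_k\Big/\sum_js_j .$$
At each point, some gap $u_2^{(k)}-u_2^{(k+1)}$ is at least $1/N=100\delta$. So $\sum s_j\ge62\delta$, and $t$ is $\ell$-Lipschitz if $\kappa$ is small.

On $\operatorname{supp}t_k$ the $k$-th gap is at least $2\delta$. Wherever this gap is positive, define
$$E_k(\tilde x)=\{\gamma\in\Gamma:\ u_2(\gamma^{-1}\tilde x)\ge u_2^{(k)}(\varpi\tilde x)\}.$$
These sets have $k$ elements and are locally constant, equivariant and nested. They are vertices of $P_0$ because $u_2$ is supported in $B(4D)$. ∎

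## 5. Lowering the dimension

In this section manifolds have no boundary, but they may be open and incomplete.

**Lemma 5.1.** *Let $\rho$ and $\omega>0$ be smooth functions on $(Y^n,g,\mu)$. Suppose $\{|\rho|\le3\}$ is compact and $|d\rho|\le\omega$ there. Then there is a smooth family $t_L:Y\to[-L,L]$, $L\ge0$, with $t_L=\pm L$ on $\{\pm\rho\ge2\}$, having the following properties.*

1. *Put $g_L=g+dt_L^2$ and $W=\sqrt{1+|dt_L|_g^2}$. On $\{|\rho|\le2\}$, with an absolute constant $C$,*
$$S(g_L,\mu)\ge S(g,\mu)+|d\log W|_{g_L}^2-C\omega^2-6|d\log\omega|_g^2 .$$
2. *The graphs of $t_L$ have uniformly bounded mean curvature. There are $L_j,c_j$ with $L_j-|c_j|\to\infty$ such that the graphs of $t_{L_j}-c_j$ converge locally in Hausdorff distance to $\Sigma\times\mathbb R$, where $\Sigma\subset\{|\rho|\le1\}$ is compact and possibly empty.*
3. *Outside a compact set $Z$ of Hausdorff dimension at most $n-8$, which is empty if $n\le7$, the set $\Sigma$ is a smooth hypersurface. There the convergence is $C^2$ with multiplicity one.*

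*Proof.* Embed a neighbourhood of $\{|\rho|\le2\}$ in a closed manifold and extend the data. Let $\zeta:\mathbb R\to[0,1]$ be smooth, with $\zeta=0$ below $-\frac12$ and $\zeta=1$ above $0$. For small $\delta>0$ put
$$A_\pm=\frac{100\,\omega\,\zeta(\pm\rho)}{(1\mp\rho)^2+\delta^2}.$$
By Lemma 4.2, with the identity profile and the barriers $\pm L$, solve
$$\operatorname{div}_\mu(\nabla t/W)=H:=A_+\tanh\big(A_+(t-L)\big)+A_-\tanh\big(A_-(t+L)\big).$$

*Curvature.* We estimate $\mathcal B=\mathcal B(\nabla t/W)$, using $|\partial_A(A\tanh Ar)|\le2|\tanh Ar|$. On $\{|\rho|\le\frac12\}$,
$$\mathcal B\ge-4|dA_+|-4|dA_-|\ge-C\omega^2-6|d\log\omega|^2 .$$
On $\{\frac12\le|\rho|\le2\}$ only one summand of $H$ is present. Write it as $Ab$, where $b$ is the hyperbolic tangent, and put $s=|dt|/W\le1$. We have $|dA|\le A|d\log\omega|+A^2/25$. Hence
$$\begin{aligned}\mathcal B&\ge A^2b^2-4|b|s|dA|+2A^2(1-b^2)s^2\\&\ge A^2\Big(\tfrac13b^2-\tfrac4{25}|b|s+2(1-b^2)s^2\Big)-6|d\log\omega|^2 .\end{aligned}$$
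The bracket is nonnegative, as one checks separately for $|b|\ge\frac12$ and $|b|\le\frac12$. Lemma 4.1 gives the inequality in (1).

*Cutting off.* Suppose $\rho(x)=1$ and $t(x)<L-3\delta$. Raise a ball of radius $\delta$, centred over $x$, until it touches the graph from below. At the contact point, comparison gives $H\ge-C'/\delta$, whereas the formula for $H$ gives $H\le-1/(C'\delta^2)$. Here $C'$ is independent of $\delta$ and $L$, so this is impossible for small $\delta$. By the maximum principle, $t\ge L-3\delta$ on $\{\rho\ge1\}$. Similarly $t\le-L+3\delta$ on $\{\rho\le-1\}$.

A subgraph with bounded mean curvature is an almost minimizer of perimeter, as one sees by calibrating with the vertically translated unit normal. We use the standard compactness and regularity theory of almost minimizers [M, Part III].

Near $\{\frac32\le\pm\rho\le2\}$, the data are bounded independently of $\delta$ and $L$. The flatness theorem and Schauder estimates show that $t\mp L\to0$ smoothly there as $\delta\to0$, uniformly in $L$. Fix a small $\delta$, and cut $t$ off to $\pm L$ in these regions. The error is absorbed in $C\omega^2$. This defines $t_L$.

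*The limit.* As $L\to\infty$, a subsequence of the subgraphs converges to an almost minimizer. This limit is monotone under vertical translation, so its far translates converge to a cylinder. A diagonal sequence gives (2). Regularity theory gives (3): the convergence is $C^2$ because $H$ is uniformly Lipschitz, and the limit has the smooth prescribed weighted mean curvature $A_--A_+$. ∎

**Proposition 5.2.** *For each $n\ge2$ there is $C_n$ with the following property. Let $(Y^n,g)$ satisfy $g\succeq V$, where $V\ge C_n\ell^2$ is smooth. Let $Y_0\subset Y$ be open, and let $v:Y_0\to\mathbb R^k$ be smooth, with $k\ge n-1$, $|dv|\le\ell$, and $\{|v|\le7\}$ compact. Then there are:*

- *a smooth path $g_s$, $0\le s\le1$, starting at $g$ and constant outside a compact set, with $g_s\ge g/C_n$ and $g_s\succeq V-C_n\ell^2$;*
- *a smooth map $\sigma':Y_0\to S^{k-1}$, equal to $v/|v|$ where $|v|\ge6$, with $|d\sigma'|_{g_1}\le C_n\ell$.*

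*Proof.* Rescale so that $\ell=1$, and argue by induction on $n$. Put $\sigma=v/|v|$. We will open a long neck around the zeros of $v$ and contract $\sigma$ along it.

**Step 1: the neck.** Choose $\mu=e^{-f}dv_g$ with $S(g,\mu)\ge V$. Let $\rho$ equal $|v|-4$ on $\{1\le|v|\le7\}$, with $\rho<-3$ where $|v|<1$ and $\rho>3$ elsewhere. Apply Lemma 5.1 with $\omega=1$. Put $V'=V-C-1$ and $\Sigma^\circ=\Sigma\setminus Z$.

The weight of $\mu$ relative to $g_L$ is $f+\log W$. By (2.1) and Lemma 5.1(1), on $(Y,g_L)$ we have
$$\mathfrak q(\psi):=Q(\psi)-\int V'\psi^2\ \ge\ \int\Big(2\big|d\psi+\tfrac12\psi\,df\big|^2+\psi^2\Big). \tag{5.1}$$
This passes to $\Sigma^\circ\times\mathbb R$. Using test functions that vary slowly along $\mathbb R$, it passes to $\Sigma^\circ$.

If $n=2$, the test function $1$ shows that $\Sigma$ is empty. Then $t_{L_j}$ omits the value $c_j$ for large $j$. Take $\sigma'=\sigma$ above that level and a constant below it, together with the path $g_L$, $0\le L\le L_j$. This starts the induction.

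Now let $n\ge3$. If $Z$ is empty, skip Steps 2 and 3, and put $\varphi=\mathcal R=0$, $h_0=g|_\Sigma$ and $\tilde\sigma=\sigma$.

**Step 2: a Hardy inequality near $Z$.** The estimates in this step hold on $\Sigma^\circ$ and on every $(Y,g_L)$, uniformly in $L$.

Embed a compact neighbourhood of $\Sigma$ isometrically in a Euclidean space. For $z\in Z$, let $d_z$ be the Euclidean distance from $z$. Bounded mean curvature gives $\Delta d_z^2\ge2(n-1)-C'd_z$. Thus, for $0<\beta<n-3$ and suitable positive constants,
$$\Delta d_z^{-\beta}\le-c'd_z^{-\beta-2}+C'. \tag{5.2}$$

Put $b=n-\frac{15}2$, so that $\mathcal H^b(Z)=0$. For each $j$, cover $Z$ by balls centred on $Z$ with $\sum r_i^b\le2^{-j}$, and place mass $r_i^b$ at each centre. Sum these measures and normalize to a probability measure $m$. Define
$$\phi_i=\int d_z^{-b-i}\,dm(z),\qquad \omega=(\phi_4/\phi_0)^{1/4}.$$
Then $\phi_0\to\infty$ at $Z$. Log-convexity of moments gives
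$$\omega\ge\phi_0^{1/b},\qquad |d\log\phi_0|\le b\omega,\qquad\phi_6/\phi_4\ge\omega^2 .$$
Since $b+4<n-3$, inequality (5.2) shows that near $Z$, for some $c_0>0$,
$$-\frac{\Delta\sqrt{\phi_0\phi_4}}{\sqrt{\phi_0\phi_4}}=-\frac{\Delta\phi_0}{2\phi_0}-\frac{\Delta\phi_4}{2\phi_4}+4|d\log\omega|^2\ \ge\ G:=c_0\omega^2+4|d\log\omega|^2 .$$
Hence $\int G\psi^2\le\int|d\psi|^2$ for $\psi$ supported near $Z$. On $(Y,g_L)$ this includes functions that do not vanish on $Z$, because $Z$ has zero capacity. Together with (5.1), we get on a fixed neighbourhood $O$ of $Z$
$$\int_O(|d\psi|^2+\omega^2\psi^2)\le C'\mathfrak q(\psi). \tag{5.3}$$

Call $\chi:Y\to[0,1]$ a *$\theta$-cutoff* if $\chi=1$ near $Z$, $\operatorname{supp}\chi\subset O\cap\{\omega\ge1/\theta\}$, and $|d\chi|\le\theta\omega$. Slowly varying functions of $\log\phi_0$ give $\theta$-cutoffs for every $\theta>0$, supported arbitrarily close to $Z$. Fix one with $\theta$ small. By (5.1) and (5.3),
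$$\int\chi^2G\psi^2\le1.1\int\big|d\psi+\tfrac12\psi\,df\big|^2+11\int\big|d\chi-\tfrac12\chi\,df\big|^2\psi^2\le0.6\,\mathfrak q(\psi). \tag{5.4}$$

**Step 3: moving the image of $Z$ out of a hemisphere.** Since $\dim Z<k-1$, there is a point $y\in S^{k-1}\setminus\sigma(Z)$. Choose conformal dilations $\Psi_s$ of the sphere, with $\Psi_0=\mathrm{id}$, such that $\Psi_1\sigma(Z)$ misses the closed hemisphere about $y$. Let $\Lambda\ge1$ bound the derivative of $(s,x)\mapsto\Psi_s(x)$.

Put $\varphi=\chi'\log\Lambda$, where $\chi'$ is a $\theta'$-cutoff supported in $\{\chi=1\}$. For a metric $h$ in dimension $d$,
$$Q_{e^{2\varphi}h}\big(e^{(1-d/2)\varphi}\psi\big)=Q_h(\psi)+\int\big(4\psi\langle d\psi,d\varphi\rangle-(d-2)|d\varphi|^2\psi^2\big)dv_h .$$
For small $\theta'$, (5.3) bounds the last integral and $\int V'(e^{2\varphi}-1)\psi^2$ together by $0.04\,\mathfrak q(\psi)$ in absolute value. Hence, for $h=g_L$ and for $h=g|_{\Sigma^\circ}$, (5.4) gives
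$$e^{2\varphi}h\succeq V'+\tfrac85e^{-2\varphi}\chi^2G. \tag{5.5}$$
The same holds with $s\varphi$ in place of $\varphi$, for $0\le s\le1$. Put
$$h_0=e^{2\varphi}g|_{\Sigma^\circ},\qquad\mathcal R=\tfrac1{10}c_0e^{-2\varphi}\chi^2\omega^2 .$$
We also take $\theta'$ so small that $C_{n-1}|d\varphi|_{h_0}^2\le\mathcal R/2$.

Apply Lemma 5.1 to $(\Sigma^\circ,h_0)$, with $\rho_1=\theta''(\log\phi_0-B)$ and the gradient bound $b\theta''\omega/\Lambda$. First take $\theta''$ small, so that the loss is at most $\frac32\Lambda^{-2}G$. Then take $B$ so large that on $\{\rho_1\ge-3\}$ we have $\chi'=1$ and $\Psi_1\sigma$ misses the hemisphere.

Letting the height parameter run from $0$ to $\Lambda$ gives a compactly supported path of metrics. Each is at least $h_0$ and is $\succeq V'+\mathcal R$. At the end, the rescaled height function $\zeta:\Sigma^\circ\to[0,1]$ has gradient at most $1/\Lambda$. It equals $1$ near $Z$ and vanishes where $\rho_1\le-2$.

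The maps $\Psi_{s\zeta}\circ\sigma$ therefore have derivative at most $2$. They join $\sigma$ to a map $\tilde\sigma$ that misses the hemisphere near $Z$.

**Step 4: induction.** On the preimage under $\tilde\sigma$ of the open hemisphere about $y$, let $v_1$ be $10$ times the projection of $\tilde\sigma$ to $y^\perp\cong\mathbb R^{k-1}$. (If $Z$ is empty, $y$ is arbitrary.) Then $|dv_1|\le20$ and $\{|v_1|\le7\}$ is compact.

Apply the proposition in dimension $n-1$, with potential $V'+\mathcal R$, and let $\sigma_1'$ be the resulting map. Replace $v_1$ by $\beta(|v_1|)\sigma_1'$. Here $\beta$ is smooth and nondecreasing, equals $6$ on $[0,6]$, and is the identity on $[7,\infty)$. Linear interpolation in this chart deforms $\tilde\sigma$ to a map that misses a cap of fixed size about $y$. Contract that map along meridians to $-y$.

Concatenating the paths of metrics, we obtain a smooth path $h_s$, $0\le s\le1$, on $\Sigma^\circ$. It is constant outside a compact set $K$ and satisfies
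$$h_s\ge h_0/C_{n-1},\qquad h_s\succeq V''+\mathcal R,\qquad V''=V'-400C_{n-1}.$$
We also have a smooth homotopy $\sigma_r$, $-1\le r\le1$, from a constant to $\sigma$, stationary near its ends. Each $\sigma_r$ has $h_1$-derivative bounded in terms of $n$.

Near $Z$, the map $\sigma_r$ is $\sigma$ followed by a map with derivative at most $C\Lambda$. Extend the homotopy to a neighbourhood of $\Sigma$ in $Y$, keeping this formula near $Z$ and keeping its endpoints equal to the constant and to $\sigma$.

**Step 5: inserting the path in the neck.** Write $t=t_{L_j}-c_j$. Choose a cutoff $\chi''$ as in Step 2, with very small parameter, supported in $\{\chi=1\}\setminus K$. If $Z$ is empty, take $\chi''=0$. Let $K'\subset\Sigma^\circ$ be a compact domain containing a neighbourhood of $\Sigma\cap\operatorname{supp}(1-\chi'')$.

Let $\alpha:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. On $K'\times\mathbb R$ consider the metrics
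$$h_{s\alpha(t/T)}+e^{2\varphi}dt^2,\qquad0\le s\le1. \tag{5.6}$$
First Dirichlet eigenfunctions on the components of a slightly larger domain give a smooth family of measures $\mu_s$ with $S(h_s,\mu_s)\ge V''+\mathcal R$ on $K'$. Apply (4.1) to the levels of $t$, with the measure $\mu_{s\alpha(t/T)}\,dt$. The loss is at most $C_{n-1}|d\varphi|^2_{h_0}+O(T^{-2})$. So for large $T$, the metrics (5.6) are $\succeq V''+\mathcal R/2-1$.

Fix such a $T$ and let $j$ be large. Identify $K'\times[-3T,3T]$ with part of the graph by normal projection, and define on $Y$
$$\hat g_s=e^{2\varphi}g_{L_j}+\big(h_{s\alpha(t/T)}-h_0\big).$$
On $K'\times[-3T,3T]$, these metrics converge in $C^1$ to (5.6) as $j\to\infty$. So they are $\succeq V''+\mathcal R/2-2$ there. Outside $K\times[-2T,2T]$ they equal $e^{2\varphi}g_{L_j}$, which is $\succeq V'+\mathcal R$ by (5.5).

To combine the two inequalities, put $\gamma=\frac\pi2(1-\chi'')\alpha_1(t/T)$. Here $\alpha_1$ is a cutoff equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Then
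$$Q(\psi)=Q(\psi\sin\gamma)+Q(\psi\cos\gamma)-4\int|d\gamma|^2\psi^2 .$$
By the choice of $\chi''$, and for large $T$, we have $4|d\gamma|^2\le\mathcal R/2+1$. Therefore $\hat g_s\succeq V''-3$ on $Y$. Also $\hat g_s\ge e^{2\varphi}g_{L_j}/(2C_{n-1})$.

The required path runs through $g_L$ for $0\le L\le L_j$, then $e^{2s\varphi}g_{L_j}$, then $\hat g_s$. Define $\sigma'$ to be $\sigma$ where $t\ge T$, to be $\sigma_{t/T}$ where $|t|\le T$, and to be constant where $t\le-T$.

The dependence on $t/T$ contributes $O(1/T)$ to the derivative. Near $Z$, the conformal factor $\Lambda$ cancels the factor $\Lambda$ in the bound of Step 4. On the rest of the neck, the bound follows from the convergence to (5.6). Taking first $T$ and then $j$ large bounds $|d\sigma'|_{\hat g_1}$ in terms of $n$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Assume $7\varepsilon<\lambda(g_0)$. Fix $D$, and hence $N$ and $P_0$. Take $g$ and $t:M\to\Delta^{N-1}$ from Proposition 4.4, with a very small Lipschitz constant $\ell'$.

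We remove the open faces of dimension at least $n-1$ from the image of $t$, in order of decreasing dimension. Let $\tau$ be the next face. The set $Y_0=t^{-1}(\operatorname{int}\tau)$ is open.

Choose affine coordinates on $\tau$, centred at its barycentre, in which $\tau$ contains the ball of radius $10$. They turn $t$ into a map $v:Y_0\to\mathbb R^{\dim\tau}$, which we may smooth near $\{|v|\le8\}$. Apply Proposition 5.2 to $v$ on $\{|v|<8\}$, and extend $\sigma'$ to $Y_0$ by $v/|v|$. On $Y_0$, replace $t$ by the point of $\partial\tau$ in the direction $\sigma'$.

The new map is continuous, and no set $\{t_k>0\}$ grows. The Lipschitz constant is multiplied by at most $C(n,N)$. The lower bound for $\lambda$ drops by at most $C(n,N)$ times the square of the previous Lipschitz constant.

There are fewer than $2^N$ steps. So for small $\ell'$ we end with $\lambda(g)\ge\lambda(g_0)-7\varepsilon$ and an $\ell$-Lipschitz map $t$ that has at most $n-1$ nonzero coordinates at each point. The map
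$$F(\tilde x)=\sum_kt_k(\varpi\tilde x)\,[E_k(\tilde x)]$$
is equivariant and $\ell$-Lipschitz. It takes values in the $(n-2)$-skeleton $P$ of $P_0$, which does not depend on $\ell$. Finally, replace $\varepsilon$ by $\varepsilon/7$. ∎

*Proof of Corollary 2.* If $\Gamma$ is torsion-free, it acts freely on $P$. Then $F$ descends to a map $\bar F:M\to X=P/\Gamma$, where $X$ is a finite complex of dimension at most $n-2$. The composite of $\bar F$ with the classifying map of the covering $P\to X$ is homotopic to $c$. Apply cellular approximation. ∎

*Proof of Theorem 3.* We use the Stolz–Jung theorem ([RS, Theorem 4.11], [F]). For $n\ge5$, a closed connected spin manifold admits positive scalar curvature if its class in $ko_n(B\Gamma)$ is represented by a spin manifold of positive scalar curvature mapping to $B\Gamma$. For an oriented manifold with non-spin universal cover, the same holds with $H_n(B\Gamma;\mathbb Z)$ and oriented representatives. The zero class is represented by $S^n$, so both conditions are sufficient.

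Necessity in (2) follows from Corollary 2.

For necessity in (1), use $\bar F:M\to X$ as above, with $\lambda(g)\ge\lambda(g_0)/2$. The complex $X$ is fixed, while the Lipschitz constant $\ell$ is arbitrarily small. Embed $X$ piecewise linearly in $\mathbb R^J$, with $8\mid J$. Let $O$ be an open regular neighbourhood containing the $3r$-neighbourhood of $X$, for some $r>0$. Smooth $\bar F$ within distance $r$, keeping its derivative $O(\ell)$.

Poincaré duality $KO_n(O)\cong KO_c^{J-n}(O)$ sends $\bar F_*[M]$ to the Gysin class $\bar F_!(1)$. Represent the Bott generator of $KO_c(\mathbb R^J)$ as the difference of a bundle $\mathcal E$ and a trivial bundle. Give $\mathcal E$ a metric connection that is trivial outside the ball of radius $r$.

Factor $\bar F$ through its graph in $M\times O$. By the real families index theorem [LaM, III.16], $\bar F_!(1)$ is the index of the family of Clifford-linear Dirac operators on $M$ twisted by $(y-\bar F)^*\mathcal E$, for $y\in O$, minus the index of the trivially twisted family. Both families extend over the one-point compactification of $O$.

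The twisting curvatures are $O(\ell^2)$, uniformly in $y$. By the Lichnerowicz formula and Kato's inequality, each operator $\mathcal D$ in these families satisfies
$$\|\mathcal D\psi\|^2\ge\big(\lambda(g)/4-O(\ell^2)\big)\|\psi\|^2 .$$
For small $\ell$ they are all invertible. Hence $\bar F_*[M]=0$ in $KO_n(X)$.

The cofibre of $ko\to KO$ has homotopy only in negative degrees. Since $\dim X\le n-2$, the Atiyah–Hirzebruch spectral sequence shows that $ko_n(X)\to KO_n(X)$ is injective. Thus $\bar F_*[M]_{ko}=0$, and therefore $c_*[M]_{ko}=0$. ∎
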